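\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Ab}{\operatorname{Ab}}

\title{ALF hyperk\"ahler 4-manifolds without curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

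This paper is about hyperk\"ahler 4-manifolds which resemble ALF gravitational instantons only in the coarse sense. Call a complete connected hyperk\"ahler 4-manifold $(M,g)$ \emph{weakly ALF} if the balls about a base point satisfy $C^{-1}R^3\le\Vol B_R\le CR^3$ for $R\ge1$, and $(M,R^{-2}g)$ converges to $\R^3$ or to $\R^3/\pm1$ in the pointed Gromov--Hausdorff sense as $R\to\infty$. We call $M$ \emph{cyclic} in the first case and \emph{dihedral} in the second. Nothing is assumed about the curvature or the topology of $M$.

Under the hypothesis $|\mathrm{Rm}|=O(r^{-2-\epsilon})$, the cyclic case was classified by Minerbe \cite{Minerbe}, and the dihedral case by G.~Chen and X.~Chen \cite[Main Theorem 2]{ChenChen}. Sun and Zhang \cite{SunZhang} weakened the hypothesis to $\mathrm{Rm}\in L^2$, and Ozuch \cite{Ozuch} showed that this is equivalent to $b_2(M)<\infty$. Li and Zhang \cite{LiZhang} treat Ricci-flat metrics with quadratic curvature decay. Each of these hypotheses forces finite topological type. The hyperk\"ahler examples of infinite type due to Anderson, Kronheimer and LeBrun \cite{AKL,Hattori} have a tri-Hamiltonian circle action, and they are classified if such an action is assumed \cite{Bielawski,Swann}. We assume neither finiteness nor symmetry.

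\begin{theorem}
(Main Theorem 1) A cyclic weakly ALF manifold is, up to scaling, a multi-Taub-NUT space with finitely or infinitely many centers.
\end{theorem}

In the dihedral case there is no circle action. Instead, the points of $M$ correspond to elliptical discs in $\R^3$. By \emph{admissible data} we mean a number $\lambda>0$ and $k$ points $P_\alpha\in\R^3$, where $0\le k\le\infty$, such that
$$P_\alpha\ne\pm P_\beta\quad(\alpha\ne\beta),\qquad \sum_\alpha\frac1{1+|P_\alpha|}<\infty .$$
For an elliptical disc $E$ centered at $0$, let $U_E$ be the function which is harmonic off $E$, equals $1$ on $E$, and is asymptotic to $\mathrm{Cap}(E)/|P|$ as $P\to\infty$. The equation
\begin{equation}\label{capacity}
\lambda\,\mathrm{Cap}(E)+\sum_\alpha U_E(P_\alpha)=2
\end{equation}
defines a hypersurface in the 5-dimensional space of such discs. Let $Y(\lambda,\{P_\alpha\})$ be the part of it where $E$ contains no nonzero $P_\alpha$. It carries an explicit hyperk\"ahler metric, described in Example \ref{ellipse-metric}.

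\begin{theorem}
(Main Theorem 2) To every dihedral weakly ALF manifold $M$ one can attach admissible data such that an open subset of $M$ is triholomorphically homothetic to an open subset of $Y(\lambda,\{P_\alpha\})$. The data determine $M$ up to scaling. If no $P_\alpha$ is nonzero, $M$ is the Atiyah--Hitchin manifold or its double cover. Otherwise $M$ is simply connected.
\end{theorem}

The case $k=\infty$ occurs, so the list of \cite{ChenChen} really has to be enlarged.

\begin{theorem}
(Main Theorem 3) All admissible data whose points are nonzero and pairwise linearly independent come from a dihedral weakly ALF manifold $M$. If $k=\infty$, then $b_2(M)=\infty$, $\int_M|\mathrm{Rm}|^2=\infty$, and $M$ has no nonzero triholomorphic Killing field.
\end{theorem}

We call these manifolds ALF-$D_\infty$. To our knowledge they are the first complete hyperk\"ahler 4-manifolds of infinite topological type which do not come from the Gibbons--Hawking ansatz.

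\begin{corollary}\label{moduli}
Two dihedral weakly ALF manifolds are triholomorphically homothetic if and only if their data agree up to reordering, changes of sign of the $P_\alpha$, and the scaling $(\lambda,P_\alpha)\mapsto(\lambda/c,cP_\alpha)$.
\end{corollary}

Two questions are left open. We do not construct the manifolds for $k=\infty$ when two of the $P_\alpha$ are linearly dependent. We also do not know whether cubic volume growth alone implies the hypothesis on the cone.

Several ingredients are borrowed. Studying $M$ through a map from its twistor space to $\cO(4)$ with fibers $\C^*$ follows \cite{CherkisKapustin,CherkisHitchin,ChenChen}. The local construction is the generalized Legendre transform \cite{LindstromRocek,IvanovRocek}. For finite $k$, equation \eqref{capacity} is a real form of the divisor constraint of \cite{CherkisKapustin,CherkisHitchin}, which Iona\c{s} \cite{Ionas} expressed through incomplete elliptic integrals. The link between such spectral curves and ellipses comes from charge two monopoles \cite{Hurtubise,AtiyahHitchin}. The three circles argument is that of Ding and Xu \cite{Ding,Xu}. Our dimension count is in the spirit of Joyce \cite{Joyce}, and period functions of holomorphic flows were studied by Suzuki \cite{Suzuki}. We have no model end and no compactification to work with. Their role is taken by the Riesz decomposition of the function $1/\mathrm{Cap}(E)$, which turns out to be superharmonic on $M$.

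Section 2 fixes notation and Section 3 contains the local theory. Section 4 constructs the map to $\cO(2)$ or $\cO(4)$. Main Theorems 1 and 2 are proved in Sections 5 and 6. Section 7 constructs the complete metrics. Section 8 finishes the proofs of Main Theorem 3 and Corollary \ref{moduli}.

\section{Definitions and Notations}

Fix $m_*\in M$. Let $r$ be the distance to $m_*$ and $B_R=\{r<R\}$. We write $f\asymp f'$ if $f/f'$ lies between two positive constants.

For $v\in\C^3$ put $\omega_v=\sum v_a\omega_a$. Complete a unit vector $u\in\R^3$ to an oriented orthonormal frame $(u,u',u'')$, and set
$$n=u'+iu'',\qquad n(\zeta)=n+2\zeta u-\zeta^2\bar n,\qquad \omega(\zeta)=\omega_{n(\zeta)} .$$
Then $\omega_n$ is a holomorphic symplectic form for the complex structure $I_u$, and $\zeta$ is a holomorphic coordinate on $S^2$ centered at $u$. The twistor space is $Z=M\times S^2$. We identify the total space $\T$ of $\cO(2)$ with the space of oriented lines in $\R^3$: the pair $(u,w)$ is the line $\{y:y\cdot n=w\}$ with direction $u$. Put $\iota(u,w)=(u,-w)$.

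Let $\cS$ be the space of real symmetric $3\times3$ matrices modulo scalars. For $A\in\cS$ put
$$z_n=A(n,n),\qquad z(\zeta)=A(n(\zeta),n(\zeta))=\sum_{j=0}^4z_j\zeta^j,\qquad z_{4-j}=(-1)^j\bar z_j .$$

\begin{definition}
An $\cO(2)$-\emph{multiplet} is a map $x:M\to\R^3$ such that $x\cdot n$ is $I_u$-holomorphic for every $u$. An $\cO(4)$-\emph{multiplet} is a map $A:M\to\cS$ such that $z_n$ is $I_u$-holomorphic for every $u$.
\end{definition}

Represent $A\in\cS$ by the matrix $Q$ with eigenvalues $a^2\ge b^2\ge0$ and $0$. Let $v_1,v_2,v_3$ be corresponding unit eigenvectors. Let $E$ be the elliptical disc with semi-axes $x=av_1$ and $bv_2$. The vector $x$ is defined up to sign when $a>b$. If $b=0$, we set $\partial E=E$.

For $P\in\R^3$ let $s_P$ be the least $s$ with $Q+s-PP^T\ge0$. Then $s_P\ge0$, with equality exactly when $P\in E$. Put
$$p(s)=\det(Q+s),\qquad \phi_P=\frac12\int_{s_P}^\infty\frac{ds}{\sqrt{p(s)}}\in(0,\infty].$$
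This is continuous in $(A,P)$. It is infinite exactly when $b=0$ and $P\in E$. The definition gives
\begin{equation}\label{bounds}
\begin{gathered}
|P|^2-a^2\le s_P\le|P|^2,\qquad (a^2+s_P)^{-1/2}\le\phi_P\le s_P^{-1/2},\\
a\phi_0=\log(a/b)+O(1).
\end{gathered}
\end{equation}
Also $\phi_P\to0$ if $a\to\infty$ and $s_P$ stays away from $0$. By the classical formula for a charged ellipsoid, $\mathrm{Cap}(E)=1/\phi_0$ and $U_E(P)=\phi_P/\phi_0$. Both increase with $E$.

\begin{example}\label{GH}
Let $V=\lambda+\sum_\alpha\frac1{2|x-P_\alpha|}$, where $\lambda\ge0$, the $P_\alpha$ are distinct, the sum converges, and $V\not\equiv0$. The Gibbons--Hawking metric $Vdx^2+V^{-1}\eta^2$, $d\eta=*dV$, extends to a complete hyperk\"ahler manifold with a circle action. The moment map $x$ is an $\cO(2)$-multiplet whose fibers are the orbits. For $\lambda>0$ we call it a multi-Taub-NUT space.
\end{example}

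\begin{example}\label{ellipse-metric}
Given admissible data, put
$$H_0=2\phi_0-\lambda-\sum_\alpha\phi_{P_\alpha},\qquad H_\alpha=\phi_{P_\alpha}-\lambda-\sum_{\beta\ne\alpha}\phi_{P_\beta}.$$
Let $Y_0,Y_\alpha\subset\cS$ be the sets where all terms of $H_0$, respectively $H_\alpha$, are finite and the sum is zero. Thus $Y_0$ is the hypersurface \eqref{capacity}. Its open subset $Y=Y(\lambda,\{P_\alpha\})$ is hyperk\"ahler for the forms \eqref{forms} with $H=H_0$, by Lemmas \ref{Legendre} and \ref{positivity}. The sheets $Y_\alpha$ will be needed to complete it.
\end{example}

We use the following standard facts on a complete noncompact hyperk\"ahler 4-manifold.

\begin{itemize}
\item[(F1)] (Cheng--Yau) If $f$ is harmonic on a ball of radius $2\varrho$, then $|df|\le C\varrho^{-1}\sup|f|$ on the concentric ball of radius $\varrho$. A harmonic function on $M$ which is bounded above by $o(r)$ is constant. In particular, a nonconstant holomorphic function of polynomial growth has a zero.

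\item[(F2)] (Li--Yau) If there is a nonconstant positive superharmonic function, the minimal Green function satisfies $G\asymp\int_r^\infty t\,dt/\Vol B_t$. By the maximum principle, a positive harmonic function outside a compact set which tends to $0$ is comparable to $G$. By Riesz's theorem, a positive superharmonic function $f$ is the sum of $\inf f$ and the Green potential of the measure $-\Delta f$.

\item[(F3)] Call a closed set \emph{negligible} if it lies in countably many submanifolds of dimension at most $2$. Such a set disconnects no connected open set. A positive harmonic function on its complement extends superharmonically, and a locally bounded one extends harmonically. A real analytic set on which a superharmonic function is infinite is negligible.

\item[(F4)] Only countably many $I_u$ admit a compact curve, since the period vector of such a curve is a positive multiple of $u$.

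\item[(F5)] Einstein metrics are real analytic. A germ of a local isometry from a simply connected analytic manifold to a complete analytic manifold extends globally.
\end{itemize}

\section{Local theory of $\cO(4)$-multiplets}

\begin{lemma}\label{rigid}
An $\cO(4)$-multiplet $A$ is an immersion at $m$ if and only if $dz_n(m)\ne0$ for all $u$. If an immersion of a connected 4-manifold is a multiplet for two hyperk\"ahler triples, then they differ by a constant factor.
\end{lemma}

\begin{proof}
Write $T_m^*M\otimes\C=\C^2\otimes S$ so that the $(1,0)$-forms at $\zeta$ are $(1,\zeta)\otimes S$. Then $dz(\zeta)=(1,\zeta)\otimes\theta(\zeta)$, where $\theta=(\theta_1,\theta_2)$ is a pair of cubics. A kernel vector of $dA$ is a relation $l_1\theta_1+l_2\theta_2=0$ with linear $l_i$. It exists exactly when $\theta$ has a zero on $S^2$.

A second triple satisfies $\omega'(\zeta)\wedge dz(\zeta)=0$. Write $\omega'(\zeta)=(\alpha,\gamma)\in\mathfrak{sl}(\C^2)\oplus\mathfrak{sl}(S)$, with entries quadratic in $\zeta$. The equation says that $\gamma\theta=\kappa\theta$ and $\alpha(1,\zeta)=-\kappa(1,\zeta)$ for a quadratic $\kappa$. Coprime cubics have no relation with quadratic coefficients, so $\gamma-\kappa=0$. Taking the trace gives $\kappa=0$. Hence $\omega'=c\,\omega$ for a function $c$, which is constant because both triples are closed.
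\end{proof}

Call a function on an open subset of $\cS$ \emph{twistorial} if it is locally a uniform limit of finite sums of functions $F(z_n)$, with $F$ holomorphic and $n$ fixed in each term. Such a function is harmonic on $\cS$, so the convergence is smooth. Its composition with a multiplet is harmonic. Its second derivative with respect to $z_i,z_j$ depends only on $i+j$.

\begin{lemma}\label{Legendre}
Let $H$ be real and twistorial, and let the trace-free symmetric matrix $K$ be its gradient. Let $\ell$ be the linear functional on quartics in $\eta$ with $\ell(\eta^j)=\ell_j:=\partial H/\partial z_j$. On $\{H=0,\ \det K\ne0\}$ the forms
\begin{equation}\label{forms}
\omega(\zeta)=\pm i\,\ell\left(\frac{dz(\eta)\wedge dz(\zeta)}{\eta-\zeta}\right)
\end{equation}
are, for one choice of sign, a hyperk\"ahler structure for which $A$ is a multiplet. The volume form is a constant multiple of $\det K\,d^5A/dH$, and for an absolute constant $c_0$,
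\begin{equation}\label{norm}
|dz_n|^2=c_0|Ku|^2/|\det K| .
\end{equation}
\end{lemma}

\begin{proof}
There is a functional $\ell'$ on polynomials of degree $8$ such that $d\ell_j=\ell'(\eta^jdz(\eta))$. As $dz(\eta)\wedge dz(\eta)=0$, the form is closed. It is divisible by $dz(\zeta)$, so $\omega(\zeta)^2=0$ and $\omega(\zeta)\wedge dz(\zeta)=0$. The coefficient of $\zeta^l$ is $\pm i\Omega_l$, where
$$\Omega_l=\sum_{j\le l<i}\ell_{i+j-l-1}\,dz_i\wedge dz_j .$$
Using $\sum\ell_jdz_j=0$ and $\ell_{4-j}=(-1)^j\bar\ell_j$, we get $\Omega_3=0$ and $\bar\Omega_l=(-1)^l\Omega_{2-l}$. So $\omega(\zeta)$ comes from a real triple with $\omega_a\wedge\omega_b=\delta_{ab}\omega_1^2$. Moreover
$$dH\wedge\Omega_0\wedge\Omega_2=\pm\det(\ell_{i+j})_{0\le i,j\le2}\,d^5z,\qquad dH\wedge dz_0\wedge dz_4\wedge\Omega_1=\pm(\ell_2^2-\ell_1\ell_3)\,d^5z .$$
Since $K(y,y)=\ell((y\cdot n(\eta))^2)$, the determinant is a constant multiple of $\det K$, and $16(\ell_2^2-\ell_1\ell_3)=|Ku|^2$. A closed triple with $\omega_a\wedge\omega_b=\delta_{ab}\omega_1^2$ and $\omega_1^2\ne0$ is hyperk\"ahler up to sign \cite[Lemma 3.1]{ChenChen}. By Lemma \ref{rigid} and the formula for the volume form, the structure does not depend on the frame. So \eqref{norm} holds for all $u$.
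\end{proof}

Let $\beta_1\ge\beta_2\ge0$ and $0$ be the eigenvalues of $Q+s_P-PP^T$. Then $\beta_2=0$ exactly when $P\in\partial E$. For $P\notin\partial E$ let $\nu$ be one of the two unit vectors in the kernel. We have $p(s_P)=\beta_1\beta_2(\nu\cdot P)^2$. Put
$$\psi(P,\nu)=\begin{cases}\phi_P&\text{if }\nu\cdot P\ge0,\\ 2\phi_0-\phi_P&\text{if }\nu\cdot P\le0.\end{cases}$$
If $b>0$, the substitution $\eta^2=p(s)$ gives
\begin{equation}\label{continuation}
\psi(P,\nu)=\phi_0-\int_0^{\sqrt{\beta_1\beta_2}\,\nu\cdot P}\frac{d\eta}{p'(s)} .
\end{equation}
So $\psi$ is the analytic continuation of $\phi_P$ through the disc. It is defined on a connected double cover of $\R^3\setminus\partial E$.

Let $C_A\subset\T$ be the curve $w^2=z(\zeta)$. It contains four lines through $P$, counted with multiplicity. Let $\mathfrak d(P,\nu)$ be the divisor formed by those with $u\cdot\nu<0$.

\begin{lemma}\label{Abel}
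(1) As functions of $A$, $\phi_0$ and $\psi(P,\nu)$ are twistorial where they are defined and finite.

(2) If $a>b>0$, the periods of $d\zeta/w$ on $C_A$ are $2\phi_0(A)\Z+2i\phi_0(-A)\Z$. The Abel map $\Ab$ based at a branch point satisfies $\Ab(\mathfrak d(P,\nu))=-\psi(P,\nu)$.
\end{lemma}

\begin{proof}
In the coordinate centered at $v_3$, with $n=v_1+iv_2$, we have $z(e^{i\theta})=-4e^{2i\theta}(a^2\sin^2\theta+b^2\cos^2\theta)$. Hence $\oint_{|\zeta|=1}d\zeta/w=\pm2\phi_0$, and $\phi_0$ is twistorial. In the same way the great circle $v_1^\perp$ gives $\pm2i\phi_0(-A)$. Lifts of these two circles meet once, so they form a basis of $H_1(C_A)$.

Now center the coordinate at $\nu$, using an eigenframe of $A-PP^T$. Then
$$B(\zeta):=z(\zeta)-(P\cdot n(\zeta))^2=\beta_1(1-\zeta^2)^2-\beta_2(1+\zeta^2)^2 .$$
It has two roots $\zeta_1,\zeta_2$ in $|\zeta|>1$, and these give $\mathfrak d(P,\nu)$. Vary $P$ with $A$ fixed. From $ds_P=2(\nu\cdot P)(\nu\cdot dP)$ and the residue theorem we get
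\begin{equation}\label{derivative}
d\psi=-\frac{\nu\cdot dP}{\sqrt{\beta_1\beta_2}}=\frac1{2\pi i}\oint_{|\zeta|=1}\frac{2\,dP\cdot n(\zeta)}{B(\zeta)}\,d\zeta=-\sum_{i=1}^2\frac{d\zeta_i}{P\cdot n(\zeta_i)} .
\end{equation}
Integrate along a path on which $P\to\infty$ with $\nu\cdot P>0$. The contour integral gives (1). In the limit $\psi\to0$, and $\mathfrak d(P,\nu)$ tends to a fiber of $C_A\to S^2$, whose Abel sum is zero. This gives (2).
\end{proof}

\begin{corollary}\label{superharmonic}
Let $A$ be an $\cO(4)$-multiplet with three distinct eigenvalues at some point. Then $\phi_0(A)$ and $\phi_0(-A)$ are superharmonic, and the eigenvalues are distinct off a negligible set.
\end{corollary}

\begin{proof}
Both functions are continuous with values in $(0,\infty]$, and are harmonic where finite. Apply (F3).
\end{proof}

\begin{lemma}\label{positivity}
On $Y_0$ and on each $Y_\alpha$ we have $b\le Ca\,e^{-\lambda a/2}$. At their points where $E$ contains no nonzero $P_\beta$, let $K$ be the gradient of $H_0$, respectively $H_\alpha$. Then $-K$ has two positive eigenvalues $\kappa_1\le\kappa_2$, and $\kappa_1\ge c/(1+a^2)$. As $a\to\infty$,
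$$\kappa_1\ge(1-o(1))\frac{\lambda}{2a^2},\qquad\kappa_2\ge\frac ca .$$
These estimates depend only on $\lambda$, and are locally uniform in it.
\end{lemma}

\begin{proof}
On each sheet $\phi_0\ge\lambda/2$, so \eqref{bounds} bounds $b$. For a unit vector $v$, let $k_v(t)$ be the mean of $v^T(Q+s)^{-1}v$ over $s\ge t$ with weight $p(s)^{-1/2}$. It decreases in $t$. For $P\notin E$, differentiation gives
\begin{equation}\label{gradient}
\nabla\phi_P=\frac{\nu\nu^T}{2\sqrt{p(s_P)}}-\frac14\int_{s_P}^\infty\frac{(Q+s)^{-1}}{\sqrt{p(s)}}\,ds .
\end{equation}
So $\nabla\phi_P(v,v)\ge-\frac12\phi_Pk_v(s_P)$, with equality if $v\perp\nu$. Similarly $\nabla\phi_0(v,v)=-\frac12\phi_0k_v(0)$ if $v\perp v_3$.

On $Y_0$ take the plane $\Pi=v_3^\perp$ and $t=0$. On $Y_\alpha$ take the plane $\Pi=\nu^\perp$ belonging to $P_\alpha$, and $t=s_{P_\alpha}$. Here $t\le s_{P_\beta}$ because $\phi_{P_\beta}\le\phi_{P_\alpha}$. In both cases the defining equation gives
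$$-K(v,v)\ge\tfrac12\lambda\,k_v(t)\qquad(v\in\Pi).$$
The weight of $[t,\infty)$ is at least $\lambda$, and that of $[T,\infty)$ is at most $2T^{-1/2}$. Hence
$$k_v(t)\ge\frac{1-2/(\lambda\sqrt T)}{T+v^TQv}.$$
Take $T=16/\lambda^2$ and $T=a$ for the two bounds on $\kappa_1$. For $\kappa_2$ take $T=a$ and $v\in\Pi\cap v_1^\perp$.
\end{proof}

Let $d_\alpha$ be the distance from $P_\alpha$ to the axis $\R u$. Call $u$ \emph{good} if $\sum_{P_\alpha\ne0}1/d_\alpha<\infty$. The mean of $1/d_\alpha$ over $S^2$ is $\pi/(2|P_\alpha|)$, so almost every $u$ is good. For good $u$, put $\epsilon_u=\frac1{100}\min\{1,\,d_\alpha:P_\alpha\ne0\}$.

\begin{lemma}\label{tube}
Let $u$ be good and $a_0$ large. Consider the $A\in\cS$ with $a>a_0$, $b\le\epsilon_u$, and $x$ within $2\epsilon_u$ of $\R u$. On this set $\sum_{P_\alpha\ne0}\phi_{P_\alpha}\to0$ as $a\to\infty$. Its intersection $Y^u$ with $Y_0$ is a connected subset of $Y$, in which every such $x$ occurs.
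\end{lemma}

\begin{proof}
We have $s_{P_\alpha}\ge d_\alpha^2/2$, so dominated convergence gives the first claim. Fix $x$ and $v_2$. The left side of \eqref{capacity} is strictly increasing in $b$. Its limit at $b=0$ is at most $1$, and it exceeds $2$ at $b=\epsilon_u$. So $Y^u$ is a circle bundle over half a solid cylinder.
\end{proof}

\section{Asymptotic behavior of weakly ALF manifolds}

Let $M$ be weakly ALF with cone $X=\R^3/\Gamma$, and put $j=|\Gamma|\in\{1,2\}$. For $R_i\to\infty$ let $M_i=(M,R_i^{-2}g)$, with the measure normalized on the unit ball. We pass to subsequences freely.

We use three properties of measured Gromov--Hausdorff convergence with $\mathrm{Ric}\ge0$ \cite{CheegerColding,AmbrosioHonda}. Sequences bounded in $W^{1,2}$ subconverge in $L^2_{\rm loc}$. Bounded sequences of harmonic functions subconverge to harmonic functions, locally uniformly and strongly in $W^{1,2}_{\rm loc}$. Every harmonic function on a ball in the limit is such a limit on smaller balls.

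\begin{lemma}
The limit measure on $X$ is a multiple of Lebesgue measure.
\end{lemma}

\begin{proof}
It has no atoms, and it satisfies the Brunn--Minkowski inequality with exponent $1/4$ \cite{Sturm}. By Borell's theorem \cite{Borell}, such a measure with full support on a convex open subset of $\R^3$ has a concave density. So the lifted density is nonnegative and concave on every line missing the origin. Hence it is constant.
\end{proof}

Call a real 1-form $\alpha$ a \emph{Dirac form} if $\alpha,I_1\alpha,I_2\alpha,I_3\alpha$ are coclosed. This means $d^*\alpha=d^+\alpha=0$, and it implies $\nabla^*\nabla\alpha=0$. Dirac forms make up a quaternionic vector space, which contains $df$ for every harmonic $f$.

\begin{lemma}\label{Dirac}
Dirac forms $\alpha_i$ on the unit balls of $M_i$, bounded in $L^2$, subconverge in $L^2$ on smaller balls to a solution $(f_0,f):\{|y|<1\}\to\R\oplus\R^3$ of
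\begin{equation}\label{Fueter}
\operatorname{div}f=0,\qquad\operatorname{curl}f=\pm\nabla f_0 .
\end{equation}
The sign depends only on conventions. If $j=2$, the solution is odd. Convergence refers to the almost orthonormal coframes constructed in the proof.
\end{lemma}

\begin{proof}
Near a point of $X\setminus\{0\}$, approximate the coordinates $y_a$ by harmonic functions $y_a^i$. Then $\langle dy^i_a,dy^i_b\rangle\to\delta_{ab}$ in $L^1$. Bochner's formula with a Cheeger--Colding cutoff gives $\nabla^2y_a^i\to0$ in $L^2$. By the Poincar\'e inequality, the functions $\langle I_ady^i_b,dy^i_c\rangle$ converge to constants.

Every orthonormal triple of covectors is an orthogonal transform of $(\xi\lrcorner\,\omega_a)_a$, where $\xi$ is its unit normal. The transformation is determined up to sign by the inner products above. It is therefore the same throughout the connected set $X\setminus\{0\}$. After one rotation of $\R^3$, the bounded fields $\xi_i$ defined by $\xi_i\lrcorner\,\omega_1=dy^i_1$ satisfy
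$$|\xi_i|\to1,\qquad\nabla\xi_i\to0,\qquad dy^i_a-\xi_i\lrcorner\,\omega_a\to0\qquad\text{in }L^2 .$$
Replacing $y$ by $-y$ replaces $\xi_i$ by $-\xi_i$.

On smaller balls $\alpha_i$ is bounded in $L^\infty\cap W^{1,2}$, by the mean value and Caccioppoli inequalities. So its inner products with $\xi_i^\flat$ and $\xi_i\lrcorner\,\omega_a$ converge in $L^2$ to functions $f_0$ and $f_a$. Test $d^*\alpha_i=0$ and $d^*I_a\alpha_i=0$ against functions of $y^i$. In the limit this gives \eqref{Fueter} off the origin. By the $L^\infty$ bound, no mass is lost at the origin and the singularity there is removable.
\end{proof}

Let $\|f\|_R^2$ be the mean of $|f|^2$ over $B_R$.

\begin{lemma}\label{three}
Let $d>0$ not be an integer, and let $R\ge R_0(d)$. If a harmonic function or Dirac form on $B_R$ satisfies
\begin{equation}\label{doubling}
\|f\|_R\le2^d\|f\|_{R/2},
\end{equation}
then it satisfies the same inequality at $R/2$.
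\end{lemma}

\begin{proof}
Otherwise there is a limit on the cone with $\|f\|_1\le2^d$, $\|f\|_{1/2}=1$ and $\|f\|_{1/4}\le2^{-d}$. Its components are harmonic, so $\|f\|_t^2=\sum_lc_lt^{2l}$ with $c_l\ge0$. Equality holds in the Cauchy--Schwarz inequality $\|f\|_{1/2}^2\le\|f\|_1\|f\|_{1/4}$. So $f$ is homogeneous of degree $d$, which is impossible.
\end{proof}

In particular, if $f=O(r^{d'})$ on $M$ with $d'<d$, then \eqref{doubling} holds at infinitely many dyadic radii, and hence at all large ones. Take a finite-dimensional space of such $f$, choose bases orthonormal for $\|\cdot\|_{R_i}$, and pass to the limit. We obtain an orthonormal family of polynomials of degree less than $d$. We call this \emph{blowing down}.

\begin{theorem}\label{multiplet}
$M$ has an $\cO(2)$-multiplet $x$ if $j=1$, and an $\cO(4)$-multiplet $A$ with $b=o(a)$ if $j=2$, such that
\begin{itemize}
\item[$(*)$] along a subsequence of any $R_i\to\infty$, the maps $x/R_i:M_i\to\R^3/\Gamma$ converge to a homothety of $X$ onto $\R^3/\Gamma$.
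\end{itemize}
If $j=2$, every $\cO(4)$-multiplet of quadratic growth is $cA+A_0$ with $c$ and $A_0$ constant.
\end{theorem}

\begin{proof}
The $\Gamma$-invariant harmonic polynomials of degree at most $j$ form a space of dimension $2j+2$. Approximate it by spaces $W_i$ of harmonic functions on $B_{R_i}$ containing the constants, with $R_i$ dyadic. For large $i$, all elements of $W_i$ satisfy \eqref{doubling} with $d=j+\frac14$ at $R_i$, and hence at all dyadic radii between $R_0$ and $R_i$. So bases orthonormal on $B_{R_0}$ converge on $M$. We obtain a space $W$ of dimension $2j+1$ of harmonic functions which vanish at $m_*$ and are $O(r^{j+1/4})$.

Let $\mathcal D$ be the quaternionic span of $dW$. Its elements are $O(r^{j-3/4})$ by (F1). It blows down to constant solutions of \eqref{Fueter} if $j=1$, and to homogeneous linear ones if $j=2$. These spaces have dimensions $4$ and $8$. So $\mathcal D\otimes\C=\C^2\otimes S$ with $\dim S\le2j$, and the $(1,0)$-forms at $\zeta$ are $(1,\zeta)\otimes S$.

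Let $F(\zeta)$ be a polynomial of degree at most $2j$ with coefficients in $W\otimes\C$. Write $dF=(F_1,F_2)$ with $F_1,F_2$ valued in $S$. Then $F(\zeta)$ is holomorphic for every $\zeta$ exactly when $F_2=\zeta F_1$. These are at most $2j(2j+2)$ linear equations in
$$(2j+1)^2=2j(2j+2)+1$$
unknowns. So there is a nonzero solution. The solutions are invariant under the real structure, so there is a nonzero multiplet $F$.

Any blow-down of $F$ is a nonzero homogeneous polynomial of degree $j$ in $y$. The limit of $dF(\zeta)$ has no $\xi^\flat$-component, by strong $W^{1,2}$ convergence. Being of type $(1,0)$, it is a multiple of $n(\zeta)\cdot dy$. So the blow-down is $c(\zeta)(y\cdot n(\zeta))^j$. The function $c$ is holomorphic on $S^2$, and hence is a real constant. The same holds for every $\cO(4)$-multiplet of quadratic growth vanishing at $m_*$ when $j=2$. So there are no two independent ones, which proves the last claim.

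If $j=2$, the sign of $c$ is the same on overlapping large annuli, so we may assume $c>0$. Then $b=o(a)$. We have also shown that $|F|\asymp\|F\|_r$ for large $r$, and this tends to infinity by (F1). Outside a compact set, the function $1/|x|$ (if $j=1$) or $\phi_0(-A)\asymp1/|x|$ (if $j=2$) is harmonic. By (F2) it is comparable to $1/r$. So $\|F\|_R\asymp R^j$, and $(*)$ follows.
\end{proof}

\section{Rigidity in the cyclic case}

\begin{lemma}\label{proper}
A complete connected hyperk\"ahler 4-manifold with a nonconstant proper $\cO(2)$-multiplet $x$ is, up to scaling, one of those in Example \ref{GH}. Moreover $x$ is a multiple of a moment map.
\end{lemma}

\begin{proof}
The multiplet condition means that $dx_a=\xi\lrcorner\,\omega_a$ for a vector field $\xi$. So $\xi$ is a triholomorphic Killing field. A regular fiber of $x$ is compact, so it contains a closed orbit, say of period $T$. The time $T$ map is a triholomorphic isometry fixing a point and a nonzero tangent vector. Hence it is the identity, and we have a tri-Hamiltonian circle action. By \cite[Theorem 3.1]{Swann}, which extends \cite{Bielawski}, the complete hyperk\"ahler 4-manifolds with an effective action of this kind are those of Example \ref{GH}.
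\end{proof}

\begin{proof}[Proof of Main Theorem 1]
Apply Theorem \ref{multiplet} and Lemma \ref{proper}. By (F1), $V^{-1}=|dx_1|^2$ is bounded. So $\lambda=\inf V>0$.
\end{proof}

\section{Classification in the dihedral case}

Let $A$ be given by Theorem \ref{multiplet}. By (F1), $|dA|\le C(1+r)$. Hence $|dx|\le C$ outside a compact set. Let $\Crit\subset Z$ be the analytic set where $dz_n=0$. Here and below, $d$ is taken along $M$ unless $u$ is said to vary.

\subsection{The circle actions}

For $\tau\in\C$ let $\Phi_\tau$ be the time one flow of the real vector field whose contraction with $\omega_n$ is $-\tau\,dz_n$. This field grows at most linearly. So $\Phi$ is a holomorphic action of $\C$ on $(M,I_u)$. It preserves $z_n$ and depends holomorphically on $\zeta$.

\begin{theorem}\label{period}
After replacing $A$ by $c'A+A_0$, with $c'\in\R\setminus\{0\}$ and $A_0\in\cS$, the stabilizer of every point of $Z\setminus\Crit$ is $(\pi/\sqrt{z_n})\Z$. It is trivial if $z_n=0$.
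\end{theorem}

\begin{proof}
Work in flow box coordinates $(\zeta,z,\tau)$ off $\Crit$. Nonzero periods are locally bounded below, and each period extends holomorphically to nearby points. A limit of periods is a period. By (F4), no stabilizer has rank two. Put $f=(\pi/\tau)^2$ where the stabilizer is $\tau\Z\ne0$, and $f=0$ elsewhere. The preceding remarks show that $f$ is continuous, and holomorphic where it is nonzero. By Rad\'o's theorem it is holomorphic on $Z\setminus\Crit$. Like $z$, it is a real section of $\cO(4)$.

As $f$ is constant on orbits, $df=c\,dz$ for a holomorphic function $c$ on $Z\setminus\Crit$. No $z_n$ is constant. So near a general point of a divisor in $\Crit$ there are coordinates $(\zeta,y,y')$ with $z=\gamma(\zeta)+y^l$ and $l\ge2$. The vector field is $y^{l-1}$ times a nonvanishing one, so nonzero periods are at least $C^{-1}|y|^{1-l}$. Thus $f=O(y^{2l-2})$, and $c$ is bounded. Hence $c$ extends to $Z$. It is constant on twistor lines and holomorphic for $\pm I_u$, so it is a real constant. Then $f-cz$ depends only on $\zeta$, and it is a real quartic. If $c\ne0$, the multiplet $f/c^2$ has the required periods.

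Suppose $c=0$, and fix $u$. Then all nonzero periods exceed some $2\tau_0>0$. Let $\chi$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|d\chi|\le C/R$. For $s\in\C$ put $\alpha(s)=\int_{z_n=s}\chi\,\omega_u$. By $(*)$ and the Poincar\'e inequality,
$$\int_\C\alpha\asymp\int_M\chi|dz_n|^2\ge C^{-1}R^5 .$$
By Stokes' theorem, the total variation of $\alpha$ is at most $C\int|d\chi||dz_n|\le CR^3$. The Sobolev inequality in the plane gives $\|\alpha\|_{L^2}\le CR^3$. So $z_n(B_{2R})$ has area at least $C^{-1}R^4$. Over each regular value in this set there is an embedded disc $\{\Phi_\tau m:|\tau|<\tau_0\}\subset B_{CR}$. The volume form is a constant multiple of $|dz\wedge d\tau|^2$. Hence $\Vol B_{CR}\ge C^{-1}R^4$, a contradiction.
\end{proof}

From now on $A$ is normalized in this way. Let
$$\tilde Z=\{(m,u,w):w^2=z_n(m)\ne0\},$$
and let $\tilde M_u$ be its fiber over $u$. By $(*)$, $z_n$ winds once along some loop, so $\tilde M_u$ is connected. The field $\xi$ with $\xi\lrcorner\,\omega_n=-dw$ generates an action of $\C/2\pi\Z\cong\C^*$ on $\tilde Z$, which is free off its fixed points. Let $\langle\cdot\rangle$ denote the average over the circle $\R/2\pi\Z$, and put $t=A(n,u)/w$.

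\begin{lemma}\label{moment}
The function $\langle t\rangle$ is real, and $\xi\lrcorner\,\langle\omega_u\rangle=-d\langle t\rangle$. Moreover $c'>0$, so $(*)$ still holds.
\end{lemma}

\begin{proof}
Near a free orbit, $\omega(\zeta)=dw\wedge d\chi$, where $\chi\in\C/2\pi\Z$ is the flow time from a holomorphic local section. Differentiate in $\zeta$ at $0$ with $m$ fixed. We get
$$2\omega_u=2\,dt\wedge d\chi+dw\wedge d\dot\chi ,$$
with $\dot\chi$ single valued. Averaging and contracting with $\xi$ gives the formula. So $\operatorname{Im}\langle t\rangle$ is constant on $\tilde M_u$. It is odd in $w$, so it vanishes.

Where $|w|\asymp r$, the field $\xi$ is bounded, and so the orbits have bounded length. If $c'<0$, then $A=-yy^T+o(r^2)$ with $|y|\asymp r$. Take a far point where $y$ makes the angle $\pi/4$ with $u$. On its orbit $t=\pm i\,y\cdot u+o(r)$, and this cannot have a real average.
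\end{proof}

\begin{theorem}\label{decay}
We have $b\le Ce^{-cr}$. In particular $\inf\phi_0>0$.
\end{theorem}

\begin{proof}
Fix a large $L$. Let $m_0$ be a far point with oriented eigenframe $e_1,e_2,e_3$, and let $B$ be the ball of radius $L$ about it. Errors $o(1)$ refer to $m_0\to\infty$. On $B$ write $v_2=\cos\theta\,e_2+\sin\theta\,e_3+o(1)$. Use the frame $(e_1,e_2,e_3)$ to define the harmonic function
$$F=\frac1{2\pi i}\oint_{|\zeta|=1}\sqrt{z(\zeta)}\,d\zeta$$
on $B$, with the branch close to $x\cdot n(\zeta)$. Expanding the square root of $z=(x\cdot n(\zeta))^2+b^2(v_2\cdot n(\zeta))^2$ gives
$$F=\frac{b^2}{4a}\,(e^{2i\theta}+o(1)).$$
Next use the frame $u=(e_2+e_3)/\sqrt2$, $u'=e_1$, $u''=(e_2-e_3)/\sqrt2$. The orbit of $m_0$ for this $u$ has length bounded independently of $L$. On it $x\cdot u$ is real and bounded, and
$$t=\frac{(x\cdot n)(x\cdot u)+b^2(v_2\cdot n)(v_2\cdot u)}{\sqrt{(x\cdot n)^2+b^2(v_2\cdot n)^2}},\qquad\text{so}\quad\operatorname{Im}t=\frac{b^2}{2a}\,(\cos2\theta+o(1)).$$
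By Lemma \ref{moment}, $\operatorname{Im}t$ vanishes somewhere on the orbit. There $\operatorname{Re}F=o(b^2/a)$. At $m_0$ we have $\theta=0$. So (F1) gives
$$b^2(m_0)\le(C/L+o(1))\sup_Bb^2\le\tfrac12\sup_Bb^2 .$$
Iterate this about $r/2L$ times and use $b\le Cr$. The last claim follows from \eqref{bounds}.
\end{proof}

On the ball of radius $\varrho=1+|z_n(m)|^{1/2}$ about $m$ we now have $|z_n|\le C\varrho^2$. So (F1) gives
\begin{equation}\label{speed}
|dz_n|\le C(1+|z_n|^{1/2}).
\end{equation}
Define $\mu:\tilde Z\to\R^3$ by $\mu\cdot n=w$ and $\mu\cdot u=\langle t\rangle$. Thus $\mu$ is a point of the line $(u,w)$. It is odd in $w$, and it does not change when the orientation of the line is reversed.

Fix $\epsilon>0$. By \eqref{speed}, the orbits in $\{|w|\ge\epsilon\}$ have bounded length. Far out in this set, choose the sign of $x$ so that $w=x\cdot n+o(1)$. Then $t=x\cdot u+o(1)$. Therefore
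\begin{equation}\label{mu}
|\mu-x|\le C(\epsilon)\qquad\text{on }\{|w|\ge\epsilon\}.
\end{equation}

\begin{theorem}\label{fibers}
For every $u$, the map $\mu$ induces a homeomorphism $\tilde M_u/S^1\to\R^3\setminus\R u$. There is a closed discrete set $\cP=-\cP$ in $\R^3\setminus\{0\}$, independent of $u$, such that the fixed points correspond to $\cP\setminus\R u$. The $\C^*$-orbits over a line not through $0$ correspond to its points in $\cP$ and to the components of their complement in the line.
\end{theorem}

\begin{proof}
Linearize the circle action at a fixed point. It preserves $\omega_n$ and is free off the fixed set, so the weights are $(1,-1)$. Thus the point is a nondegenerate critical point of $w$.

Elsewhere $dw\ne0$, and $\langle t\rangle$ is strictly monotone along the imaginary flow, because $\langle\omega_u\rangle$ is K\"ahler. So the induced map has discrete fibers, and it is a local homeomorphism off the fixed points. It is proper by \eqref{mu}. Hence it is a connected covering over the complement of a closed discrete set.

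The covering is trivial over a ball of radius $R/2$ whose center is at distance $R$ from the axis. By \eqref{mu} and $(*)$, two points over the center are joined by a path of length $o(R)$, and this path stays over the ball. So the degree is one. The preimage of a small punctured ball is then connected, so the remaining fibers are single orbits too.

A nondegenerate critical point moves holomorphically with $\zeta$. Along this family $dw=2t\,d\zeta$ at $\zeta=0$, and $t=\langle t\rangle$. Comparing with $w=\mu\cdot n(\zeta)$ gives $d\mu\cdot n=0$. So $d\mu=u\,\alpha$ for a 1-form $\alpha$ on an open subset of $S^2$. Differentiating gives $du\wedge\alpha=0$, so $\alpha=0$.

Therefore the set of $u\notin\R P$ for which $\mu^{-1}(P)$ is a fixed point is open. It is closed by properness. This defines $\cP$. The last claim follows from the monotonicity of $\langle t\rangle$.
\end{proof}

\subsection{The fibers over $z=0$}

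\begin{lemma}\label{curve}
We have $b\not\equiv0$, and $\Crit$ has complex dimension at most $1$. In particular, $A$ is an immersion off a negligible set.
\end{lemma}

\begin{proof}
Suppose $b\equiv0$, so that $A=xx^T$. Choose $u$ with no compact curves. Every component of $\{z_n=0\}$ leaves the compact set $A^{-1}(0)$, and so has even multiplicity. Hence $\sqrt{z_n}$ is defined on a connected unbranched double cover of $M$. On this cover $x$ is continuous and single valued. Each $x\cdot n(\zeta)$ has a holomorphic square, so $x$ is a proper $\cO(2)$-multiplet. By Lemma \ref{proper}, $x^{-1}(0)$ is one orbit of a circle action. The deck transformation preserves this orbit and reverses the action. So it has a fixed point, a contradiction.

By Theorem \ref{fibers}, a divisor in $\Crit$ would be a multiple component of $\{z=0\}$. By (F4) it has a point with $A\ne0$, so its projection to $M$ has interior. There $z(\zeta)$ has a double root, which means that $A$ has a repeated eigenvalue. This contradicts Corollary \ref{superharmonic}. The last claim follows from Lemma \ref{rigid}.
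\end{proof}

Below, $R$ is always chosen so that no $P\in\cP$ has $|P|=R$. Let $\T_R=\{|w|<R\}\subset\T$. Each line in $\T_R$ has a point where it enters the ball $\{|y|\le R\}$. Over lines with $w\ne0$, the $\C^*$-orbits through these entry points form a principal bundle $\mathcal B$. Let $\cL$ be the associated line bundle and $\rho:\mathcal B\to\cL\setminus0$ the tautological map. We choose the weight $\pm1$ so that $|\rho|$ decreases as $\langle t\rangle$ increases. For $P\in\cP$ put
$$D_P=\{w=P\cdot n,\ (\mu-P)\cdot u\ge0\}\subset\tilde Z .$$
This is a divisor: along the fixed points with $\mu=P$ it is one of the two branches of $\{w=P\cdot n\}$, and elsewhere it is open and closed in that set.

Let $\tilde Z_R$ be the union of the $\C^*$-orbits meeting $\{|\mu|<R\}$. The complement of $\mathcal B$ in it consists of the $D_P$ with $|P|<R$. Along a sequence tending to this complement, $|\rho|$ is bounded and no limit lies in $\mathcal B$. So $\rho\to0$, and $\rho$ extends holomorphically to $\tilde Z_R$. It vanishes simply on $D_P$. Indeed, in linearizing coordinates at a general fixed point, $\rho$ is the coordinate of the same weight times an invariant unit.

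Call a point of $\{z=0\}\setminus\Crit$ a \emph{regular zero}. Through it there is a local holomorphic section $\sigma(\zeta,z)$ of the map $(\zeta,z)$. It gives the section $\sigma(\zeta,w^2)$ of $\tilde Z\to\T$.

\begin{lemma}\label{ratio}
(1) Let $\sigma_1,\sigma_2$ be sections through regular zeros over the same $u$. For this $u$ and all small $w\ne0$, we have $\sigma_2(w^2)=f(w)\cdot\sigma_1(w^2)$, where $f$ is holomorphic at $0$ and $f(0)=\pm1$.

(2) The set $\cP$ does not accumulate at $0$.
\end{lemma}

\begin{proof}
(1) The map $\Phi_\tau$ acts as $e^{\pm2iw\tau}$. This settles the case where the two zeros lie in one $\Phi$-orbit. In the other case, $f=\rho(\sigma_2)/\rho(\sigma_1)$ is a meromorphic function on a punctured disc; on each compact subset we compute it with a large $R$. Suppose $|f(w_i)-1|\le C|w_i|$ for a sequence $w_i\to0$. We may perturb $w_i$ so that its line misses $\cP$. Then $\sigma_2(w_i^2)=\Phi_{\tau_i}\sigma_1(w_i^2)$ with $\tau_i$ bounded, and in the limit the zeros lie in one orbit. So $w/(f-1)\to0$, and $f$ is meromorphic at $0$. Finally $f(w)f(-w)=1$.

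(2) By (F1) and Lemma \ref{curve}, the $u$ which have a regular zero form an open set with countable complement. So it is connected. Join some $u$ to $-u$ by a finite chain of discs, each carrying a section $\sigma$. Choose the last section to be the image of the first under the real structure.

Let $P\in\cP$ be very small. On each disc, evaluate the sign of $(P-\mu)\cdot u$ at the point of the section over the line through $P$ with direction $u\notin\R P$. The sections contain no fixed points, so this sign is constant on each disc. On each overlap, fix in advance a direction not parallel to any point of $\cP$. By (1), the two signs agree there once $P$ is small enough. But the signs at $u$ and $-u$ are opposite.
\end{proof}

\subsection{The Riesz decomposition}

Fix $P\in\cP$. Let $U_P\subset M$ be the set where the quartic of $A-PP^T$ has four distinct roots $u$, none parallel to $P$. If $m\to\infty$ with the line $\R x$ staying away from $\R P$, we say that $m\to\infty$ \emph{transversally} to $P$. At such points $A-PP^T$ eventually has distinct eigenvalues, by Theorem \ref{decay}. So $M\setminus U_P$ is negligible, by Corollary \ref{superharmonic}. Let $M_R$ be the component of $\{a<R\}$ which contains $m_*$.

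\begin{lemma}\label{signs}
(1) There is a continuous choice $\nu_P$ of $\nu$ on $U_P$ such that $D_P$ cuts the divisor $\mathfrak d(P,\nu_P)$ on $C_{A(m)}$. As $m\to\infty$ transversally to $P$, eventually $\nu_P\cdot P>0$.

(2) The function $\psi_P=\psi(P,\nu_P)$ extends to a positive superharmonic function on $M$ with infimum $0$, and $\psi_{-P}=\psi_P$.

(3) If $R$ is large, then $\psi_P=\phi_P$ is harmonic on $M_R$ for all $|P|>R$. The part of $\tilde Z$ over $M_R$ lies in $\tilde Z_R$.
\end{lemma}

\begin{proof}
(1) For $m\in U_P$ and a root $u$, the point $(m,u,P\cdot n)$ has $\mu\ne P$. Otherwise it would be fixed, so $t=P\cdot u$ and the root would be double. Thus the sign of $(P-\mu)\cdot u$ is locally constant, and it is odd in $u$.

The four roots are $\pm\cos\theta\,e_1\pm\sin\theta\,e_3$, where $e_1,e_3$ are the top and bottom eigenvectors of $A-PP^T$. So the sum of the two roots with positive sign is a nonzero multiple of $e_1$ or of $e_3$. The same alternative holds throughout the connected set $U_P$.

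Let $m\to\infty$ transversally. The four lines are exponentially close to those joining $P$ to $\pm x$, and they stay away from $0$. By \eqref{mu}, the positive roots are close to the directions of $P-x$ and $P+x$. Their sum is asymptotic to $2P^\perp/a$, where $P^\perp$ is the part of $P$ orthogonal to $x$. So it is a multiple of $e_3$. Let $\nu_P$ be the normalized sum.

(2) By Lemma \ref{Abel}, $\psi_P$ is positive and harmonic off a negligible set. Apply (F3). As $m\to\infty$ transversally, $\psi_P=\phi_P\to0$. Since $\mu$ is odd in $w$, we have $\nu_{-P}=-\nu_P$.

(3) By (F3), the sign of $\nu_P\cdot P$ is constant on each component of $\{P\notin E\}$. By $(*)$, there is a path from $m_*$ to infinity on which $\R x$ makes an angle at least $\pi/4$ with $P$ once $r\ge R_1$. Here $R_1$ is independent of $P$. If $|P|>R$ and $R$ is large, then $P\notin E$ on this path and on $M_R$. So $\nu_P\cdot P>0$ on $M_R$, and the first claim follows.

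For $m\in M_R\cap U_P$, a root $u$ has $|P\cdot n|\le a<|P|$, so $u\cdot P\ne0$. Scaling $P$ to infinity with $A$ fixed shows that $u\cdot P$ and $u\cdot\nu_P$ have the same sign. Hence $\mu$ lies on the side of $P$ which faces the ball $\{|y|<R\}$. Consider the other branch of $\{w=P\cdot n\}$, including the fixed points. Over $M_R$ it has finite fibers, so its projection to $M_R$ is open. The projection misses the dense set $U_P$, so it is empty. This proves the second claim.
\end{proof}

Choose one point $P_\alpha$ from each pair $\pm P$ in $\cP$.

\begin{theorem}\label{Riesz}
If $\phi_0$ is constant on $M$, then $\cP$ is empty. Otherwise there is a constant $N\ge0$ such that
\begin{equation}\label{identity}
N\phi_0=N\inf\phi_0+\sum_\alpha\psi_{P_\alpha}.
\end{equation}
In particular $\sum1/|P_\alpha|<\infty$.
\end{theorem}

\begin{proof}
Take $R$ so large that Lemma \ref{signs}(3) holds and every $z_n$ has a zero in $M_R$. The latter is possible because zeros persist when $u$ varies.

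\emph{Step 1: $\cL$ extends to $\T_R$.} For all but finitely many $u$, there is a regular zero in $M_R$ and $u$ is not parallel to any $P\in\cP$ with $|P|<R$. Near $(u,0)$, declare $\rho(\sigma(\zeta,w^2))$ to be a frame of $\cL$. By Lemma \ref{ratio}(1), two such frames differ by a holomorphic unit. With this extension, $\rho$ is holomorphic and nonzero at the regular zeros in $M_R$ over these $u$.

Let $u$ be exceptional, and choose a zero over it in $M_R$. Through it take a germ of a smooth surface in $Z$ which contains no branch of the curves $\Crit$ and $\{\zeta=z=0\}$. The surface is finite over the $(\zeta,z)$-plane, of some degree $e$. The product of the values of $\rho$ on its sheets is a nonzero holomorphic section of $\cL^e$ on a punctured ball about $(u,0)$. Its divisor extends over the puncture by the Remmert--Stein theorem. So $\cL^e$ is trivial on the punctured ball. The Picard group of a punctured ball in $\C^2$ is $H^1(\cO)$, which has no torsion. Hence $\cL$ is trivial there, and it extends.

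\emph{Step 2: Abel's theorem.} Identify $\cL$ smoothly with a bundle pulled back from $S^2$. Then
$$\Theta(m,u,w)=\rho(m,u,w)/\rho(m,u,-w)$$
is a function. For fixed $m$, off the zeros and poles, $\bar\partial\log\Theta$ on $C=C_{A(m)}$ is the restriction of a fixed smooth $(0,1)$-form $\varpi$ on $\T_R$. This form satisfies $\iota^*\varpi=-\varpi$.

Let $U\subset M_R$ consist of the points which lie in $U_P$ for all $|P|<R$, and at which the roots of $z$ are simple, regular and not exceptional. Its complement is negligible. For $m\in U$, the divisor of $\Theta$ on $C$ is
$$\sum_{|P|<R}\big(\mathfrak d(P,\nu_P)-\iota\,\mathfrak d(P,\nu_P)\big).$$
Let $\gamma$ be a simple loop avoiding this divisor and homologous to a lift of the circle $v_1^\perp$. By Lemma \ref{Abel}, $\varphi=\operatorname{Re}\Ab$ has a single valued branch on $C\setminus\gamma$, with jump $2\phi_0$. Let $W$ be the winding number of $\Theta$ on $\gamma$, suitably oriented. Stokes' theorem for $\varphi\,d\arg\Theta$ gives
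\begin{equation}\label{reciprocity}
\sum_{q\in C}\operatorname{ord}_q(\Theta)\,\varphi(q)=2W\phi_0+h,\qquad h=-\frac1{2\pi}\operatorname{Im}\int_C\frac{d\zeta}w\wedge\varpi .
\end{equation}
Here we used $\int_Cw^{-1}d\zeta\wedge d\log|\Theta|=0$.

The $d\bar\zeta$-coefficient of $\varpi$ is odd in $w$, so it is $O(|w|)$. Hence the integrand in $h$ is bounded by a constant times $1+|z'(\zeta)/z(\zeta)|$. This is integrable uniformly over all quartics. So $h$ is bounded near every point of $M_R$.

By Lemma \ref{Abel}, each pair $\pm P$ contributes $-4\psi_P$ modulo $2\phi_0$ to the left side of \eqref{reciprocity}. Therefore
\begin{equation}\label{NR}
N_R\phi_0-\sum_{|P_\alpha|<R}\psi_{P_\alpha}=\frac h4
\end{equation}
with $2N_R\in\Z$. By continuity, $N_R$ is constant on the connected set $U$.

\emph{Step 3.} By (F3), the function \eqref{NR} is harmonic on $M_R$. With Lemma \ref{signs}(3), we get $N_R\Delta\phi_0=\sum_\alpha\Delta\psi_{P_\alpha}$ as measures on $M_R$. If $\phi_0$ is constant, every $\psi_P$ is harmonic and hence constant. This is impossible by Lemma \ref{signs}(2), so $\cP$ is empty. Otherwise $\Delta\phi_0\ne0$, so $N_R=N$ is independent of large $R$, and $N\ge0$. Now (F2) gives \eqref{identity}. Evaluate it at a general point and use $\psi_P\ge\phi_P\ge(a^2+|P|^2)^{-1/2}$. This gives the last claim.
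\end{proof}

\begin{lemma}\label{N}
If $\phi_0$ is not constant, then $N=1$ or $N=2$.
\end{lemma}

\begin{proof}
Choose a good $u$ and put $\epsilon=\epsilon_u$. Let $F\subset M$ be the set of far points with $\epsilon/2<|z_n|^{1/2}<\epsilon$. On $F$ the disc $E$ lies within $2\epsilon$ of $\R u$, so it misses $\cP$. By Theorem \ref{fibers} and \eqref{mu}, the imaginary flow joins any point of $F$ to infinity through points with the same property. This path is transversal to every $P$. So
\begin{equation}\label{main-sheet}
\psi_P=\phi_P\quad\text{on }F\text{ for all }P\in\cP .
\end{equation}
Take $R$ large, and a circle orbit $m_\theta$ in $F$ on which $a=R/3+O(1)$. It lies in $M_R$ by $(*)$. The orbits which meet a negligible set fill a set of measure zero, so we may assume that it lies in $U$.

The quartic $z(\zeta)$ is exponentially close to $(x\cdot n+2\zeta\,x\cdot u-\zeta^2x\cdot\bar n)^2$. So it has exactly two roots in the disc $|\zeta|\le6\epsilon/R$. The part $\mathcal A_\theta$ of $C_{A(m_\theta)}$ over this disc is an annulus, and $|w|\le6\epsilon$ on it. In the slab $|y\cdot u|\le R$, the lines of $\mathcal A_\theta$ stay within $20\epsilon$ of $\R u$. So they contain no $P\in\cP$ with $|P|<R$. In a frame pulled back from the disc, $\rho$ is therefore a nowhere zero function on $\mathcal A_\theta$. Let $W'$ be its winding number around the annulus. Take a boundary circle as $\gamma$. Since $\iota$ reverses its homology class, $W=\pm2W'$.

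Now fix $A$, and move a point $P$ with $|P|<R$ to infinity perpendicularly away from the axis. Keep $\nu\cdot P>0$. The lines through $\pm P$ never lie in the annulus. So the contribution of $\pm P$ to \eqref{reciprocity} varies continuously. It is congruent to $-4\phi_P$ modulo $2\phi_0$. It tends to $0$, because the zeros and poles merge in pairs. Hence it equals $-4\phi_P$. Comparing with \eqref{NR} gives $N=-W/2=|W'|$.

The annuli $\mathcal A_\theta$ form a bundle over the circle, and $\rho$ has no zero on it. The two loops $(m_\theta,u,\pm w)$ are sections of this bundle. So their difference is homologous to an integer multiple $l\gamma$. They are circle orbits traversed in opposite senses, so $\rho$ winds $+1$ on one and $-1$ on the other. Hence $lW'=\pm2$.
\end{proof}

\begin{proof}[Proof of Main Theorem 2]
Suppose first that $\phi_0$ is not constant. Then $\cP\ne\emptyset$, by \eqref{identity} and Lemma \ref{N}. Put $\lambda=N\inf\phi_0$, which is positive by Theorem \ref{decay}. If $N=1$, add the origin to the list of points $P_\alpha$. These data are admissible. By \eqref{identity} and \eqref{main-sheet}, $H_0(A)=0$ on a dense open subset of $F$. By Lemmas \ref{curve} and \ref{rigid}, $A$ maps an open subset of $F$ homothetically onto an open subset of $Y^u$.

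To see that $M$ is simply connected, choose $u$ with a regular zero and a fixed point. The circle orbits are contractible, so $\pi_1(\tilde M_u)=\pi_1(\R^3\setminus\R u)$. Hence $z_n$ induces an isomorphism $\pi_1(\{z_n\ne0\})\to\pi_1(\C^*)$. The generator bounds a disc through the regular zero. Since this group maps onto $\pi_1(M)$, we get $\pi_1(M)=1$.

The set $Y^u$ is connected. By (F5), two manifolds with the same data are therefore locally homothetic, and then globally homothetic.

If $\phi_0$ is constant, then $A$ maps $M$ into $Y=Y(2\phi_0,\emptyset)$. By Lemmas \ref{curve} and \ref{rigid} and analyticity, it is a local homothety. So it is a covering. The manifold $Y$ is the space of nondegenerate ellipses up to scale, which retracts to $\R\mathbb P^2$. Thus $M$ is $Y$ or its double cover. The Atiyah--Hitchin manifold is dihedral ALF and not simply connected \cite{AtiyahHitchin}, so it is $Y$. To the double cover we attach the data $\lambda=\phi_0$, $k=1$, $P_1=0$.
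\end{proof}

\section{Construction of ALF-$D_\infty$ manifolds}

In this section the data are admissible, and the points are nonzero and pairwise linearly independent. For each pair $(A,P_\alpha)$ consider the vector $\varsigma_\alpha=\sqrt{\beta_2}\,\nu$. It is defined up to sign, and it is zero when $P_\alpha\in\partial E$. Let $M$ be the set of sequences $(A,\varsigma_1,\varsigma_2,\dots)$ such that either
\begin{itemize}
\item $A\in Y_0$, and $\varsigma_\beta\cdot P_\beta\ge0$ for all $\beta$; or
\item for some $\alpha$, $A\in Y_\alpha$, $\varsigma_\alpha\cdot P_\alpha\le0$, and $\varsigma_\beta\cdot P_\beta\ge0$ for all $\beta\ne\alpha$.
\end{itemize}

\begin{theorem}\label{complete}
The forms \eqref{forms} make $M$ a complete connected hyperk\"ahler manifold, and $A$ is a proper $\cO(4)$-multiplet on it.
\end{theorem}

\begin{proof}
\emph{Properness.} On $Y_\alpha$ we have $\phi_{P_\alpha}\ge\lambda$. So by \eqref{bounds}, a bounded set meets only finitely many sheets. A degenerate disc contains at most one $P_\alpha$, so at most one $\phi_{P_\alpha}$ is unbounded near it. Also $\phi_{P_\alpha}\le\phi_0$. Hence no term can blow up along a bounded sequence in a sheet. So the sheets are closed, and $A$ is proper.

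\emph{Smoothness.} Where $E$ contains no $P_\alpha$, $M$ is locally one sheet. There Lemmas \ref{Legendre} and \ref{positivity} apply. If $P_\alpha\in E$, the equations force $b>0$ and $P_\beta\notin E$ for $\beta\ne\alpha$. Near such a point, $M$ is the zero set of
$$H=2\phi_0-\lambda-\psi(P,\nu)-\sum_{\beta\ne\alpha}\phi_{P_\beta}$$
in the space of pairs $(A,\varsigma)$, where $P=P_\alpha$ and $\varsigma=\varsigma_\alpha$. If $\varsigma\ne0$, this space is locally $\cS$, and $H$ is twistorial. The estimates of Lemma \ref{positivity} extend by continuity, since they hold on nearby level sets with a nearby $\lambda$.

Near $\varsigma=0$, the space of pairs is parametrized by
$$A=PP^T+yy^T-\varsigma\varsigma^T,\qquad y\perp\varsigma .$$
Since $b>0$, the vectors $y$ and $P$ are independent. By \eqref{continuation}, $H$ is smooth in $(y,\varsigma)$, and $\partial_\varsigma H\ne0$ at $\varsigma=0$. So $M$ is a smooth manifold there.

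The divisor $\mathfrak d(P,\nu)$ lies over the directions of $\pm y-\varsigma$. These are smooth functions $\zeta_1,\zeta_2$, and $w_i=P\cdot n(\zeta_i)\ne0$. By \eqref{derivative}, $\psi$ differs from $-\sum_i\int^{\zeta_i}d\zeta/w$ by a smooth function of $A$. When $A$ varies, $d\zeta_i=-dz(\zeta_i)/B'(\zeta_i)$. So \eqref{forms} is a smooth form plus a constant times
$$\sum_{i=1}^2\frac{d\zeta_i\wedge dz(\zeta)}{w_i(\zeta_i-\zeta)} .$$
This is smooth for $\zeta\ne\zeta_1,\zeta_2$, so the triple extends smoothly.

The Jacobian of $(y,\varsigma)\mapsto A$ is comparable to $|\varsigma|^2$. Since $\partial_\varsigma H\ne0$ and $\partial_\varsigma A=O(|\varsigma|)$, we have $|K|\ge c/|\varsigma|$. Hence $\det K=\kappa_1\kappa_2(\kappa_1+\kappa_2)\ge c/|\varsigma|^2$. By Lemma \ref{Legendre}, the volume form does not vanish at $\varsigma=0$. So $M$ is hyperk\"ahler.

\emph{Completeness.} By \eqref{norm}, the quadratic form $u\mapsto|dz_n|^2/c_0$ has eigenvalues
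\begin{equation}\label{eigenvalues}
\frac1{\kappa_1}+\frac1{\kappa_2},\qquad\frac1{\kappa_1}-\frac1{\kappa_1+\kappa_2},\qquad\frac1{\kappa_2}-\frac1{\kappa_1+\kappa_2}.
\end{equation}
So $|dA|\le C(1+a)$. As $A$ is proper, every component of $M$ is complete, and $A$ has at most quadratic growth on it.

\emph{Connectedness.} Choose a good $u$ with no compact curves. By (F1), $z_n$ vanishes on a noncompact curve in each component. Far along this curve, $|x\cdot n|\le b\to0$. By Lemma \ref{tube}, all $\phi_{P_\alpha}<\lambda$ there, so the curve enters $Y^u$. This set is connected.
\end{proof}

\begin{theorem}\label{cone}
$M$ is a dihedral weakly ALF manifold, and $A$ satisfies $(*)$.
\end{theorem}

\begin{proof}
\emph{Step 1: a sharp gradient bound.} Put $L=c_0/(2\lambda)$. By Lemma \ref{positivity} and \eqref{eigenvalues}, $|dz_n|^2\le(4L+o(1))a^2$. The proof of \eqref{speed} applies to $M$. It shows that this quadratic form in $u$ is $O(1)$ at $u=v_1$. Also $|z_n|=a^2(|u\times v_1|^2+o(1))$. Hence, for each $\delta>0$,
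\begin{equation}\label{sharp}
|d\sqrt{z_n}|^2\le L+o(1)\qquad\text{on }\{|z_n|\ge\delta a^2\}.
\end{equation}

Fix a good direction, and consider the points given by Lemma \ref{tube} with $x$ on its axis. We claim that equality holds in \eqref{sharp} at these points as $a\to\infty$. Write $P=P_\alpha$ and $s=s_P\ge d_\alpha^2/2$. From $(Q+s)\nu=(\nu\cdot P)P$ we get
$$\beta_1\beta_2=p(s)\,|(Q+s)^{-1}P|^2\ge a^2d_\alpha^2/2 .$$
Then \eqref{gradient} and $|P\cdot v_1|^2\le a^2+s$ give
$$a^2|\nabla\phi_P\,v_1|\le\frac{a^2|P\cdot v_1|}{2(a^2+s)\sqrt{\beta_1\beta_2}}+\frac{\phi_P}2\le\frac{\min(1,|P|/a)}{d_\alpha}+\frac{\phi_P}2 .$$
The sum over $\alpha$ tends to $0$. By symmetry, $v_1$ is an eigenvector of $\nabla\phi_0$, so $2a^2|\nabla\phi_0\,v_1|\le\phi_0\to\lambda/2$. Thus $a^2\kappa_1\le a^2|Kv_1|\le\lambda/2+o(1)$. So the first two numbers in \eqref{eigenvalues} are both $(2/\lambda+o(1))a^2$. This proves the claim.

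\emph{Step 2: volume growth.} By Corollary \ref{superharmonic} and (F2),
$$\frac1a\asymp\phi_0(-A)\asymp\int_r^\infty\frac{t\,dt}{\Vol B_t}.$$
The right side changes by a bounded factor when $r$ doubles. So (F1) gives $|dA|\le Ca^2/r$. At the points of Step 1 we have $|dA|\ge ca$, and hence $a\ge cr$. These points occur for all large $a$. So $a\asymp r$ everywhere at infinity, and the integral is comparable to $1/r$. Its part over $[r,2r]$ gives $\Vol B_{2r}\ge cr^3$. For a fixed large $C$, its part over $[r,Cr]$ is at least $c/r$. This gives $\Vol B_r\le C'r^3$.

\emph{Step 3: the cone.} Let $X$ be a limit of rescalings $M_i$, with base point $*$. The maps $x/R_i$ converge to a Lipschitz map $x_\infty:X\to\R^3/\pm1$ with $|x_\infty|\asymp d(*,\cdot)$. The ball of radius $t$ about $*$ has measure $O(t^3)$. So $*$ has zero capacity, and $X\setminus\{*\}$ is connected by the Poincar\'e inequality.

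Near a point of $X\setminus\{*\}$ choose a sign for $x_\infty$. For $u$ not parallel to $x_\infty$, the function $x_\infty\cdot n$ is a limit of the harmonic functions $\sqrt{z_n}/R_i$. By \eqref{sharp} and Bochner's formula, $L+o(1)-|d\sqrt{z_n}|^2$ is nonnegative and superharmonic. By the weak Harnack inequality, if its infimum on a ball tends to $0$, then so does its mean. Start at the points of Step 1 and continue along chains of balls. We find that $|\nabla(x_\infty\cdot n)|^2=L$ almost everywhere, locally for an open set of $u$. So the components of $x_\infty$ have Gram matrix $\frac L2\mathrm{Id}$.

As in Lemma \ref{Dirac}, the Hessians of the approximating harmonic functions tend to $0$ in $L^2$. By the almost splitting theorem \cite{CheegerColding}, every blow-up of $X$ at base points in a compact subset of $X\setminus\{*\}$ is a product $\R^3\times X'$. The map $\sqrt{2/L}\,x_\infty$ blows up to the projection. Each blow-up is a collapsed limit of Ricci-flat 4-manifolds, so it has Hausdorff dimension at most $3$ \cite{CheegerColding}. Hence $X'$ is a point.

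It follows that $\sqrt{2/L}\,x_\infty$ is locally injective, open and length preserving on $X\setminus\{*\}$. It is proper, so it is a Riemannian covering of $(\R^3\setminus0)/\pm1$. Thus $X$ is $\R^3/\pm1$ or $\R^3$. The set of limits is connected, so only one of the two occurs.

If it were $\R^3$, then $M$ would be multi-Taub-NUT by Main Theorem 1. Its circle orbits have bounded length. So by (F1), a harmonic function which is $O(r^d)$ and has mean zero on the orbits is $O(r^{d-1})$, and hence zero. Thus $A$ would be invariant under the circle. But $A$ is an immersion on $Y$.
\end{proof}

\section{The moduli and the topology}

\begin{proof}[Proof of Main Theorem 3]
Let $M$ and $A$ be as in Section 7. The normalized multiplet of Section 6 is $c'A+A_0$ with $c'>0$. Both multiplets have $b\to0$, and by $(*)$ the vector $x$ approaches every direction. So $A_0$ is scalar on every plane, and $A_0=0$ in $\cS$. After scaling the data we may assume $c'=1$.

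The map $A$ is an immersion except where some $\varsigma_\alpha=0$. At such a point it has rank $3$, and $dz_n=0$ exactly for $u=\pm y/|y|$. There $A=P_\alpha P_\alpha^T+yy^T$, so the fixed points have $\mu=\pm P_\alpha$.

Such a point exists for every $\alpha$. Indeed, among the ellipses with $P_\alpha$ as a semi-axis, the left side of \eqref{capacity} runs from $1$ to $\infty$. So $\cP=\{\pm P_\alpha\}$.

If $k\ge1$, compare $H_0=0$ with \eqref{identity} far out in $Y^u$. There $\sum\phi_{P_\alpha}$ is positive and tends to $0$. We get $N=2$ and $2\inf\phi_0=\lambda$. If $k=0$, then $M=Y$. So $M$ has the given data.

Let $k=\infty$, and fix a good $u$. In $\R^3\setminus\R u$ choose any finite number of arcs, each meeting $\cP$ exactly in its two ends. Choose them so that the arcs and their negatives are all disjoint. By Theorem \ref{fibers}, their preimages give disjoint spheres in $M$. Each sphere has self-intersection $-2$, since both of its fixed points have weights $(1,-1)$. Hence $b_2(M)=\infty$. The energy is then infinite, because finite energy implies finite $b_2$ \cite{SunZhang,Ozuch}.

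Finally, $M$ is simply connected. So a nonzero triholomorphic Killing field would have a moment map $x'$ with $x'(m_*)=0$. The function $1/|x'|$ is positive and superharmonic, so it is at least $c/r$ for large $r$ by (F2). Thus $x'=O(r)$. Its blow-down would be a nonzero even polynomial of degree at most one which vanishes at $0$. There is no such polynomial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
Equivalent data give hypersurfaces which differ by a dilation of $\cS$. So the manifolds are homothetic, by Lemma \ref{rigid} and Main Theorem 2. Conversely, by Theorem \ref{multiplet} and the argument above, a multiplet of quadratic growth with $a\to\infty$ and $b\to0$ is unique up to a positive factor. Its critical points determine $\cP$. If $\cP\ne\emptyset$, then \eqref{identity} determines $N$ and $\lambda$. If $\cP=\emptyset$, the two possibilities are distinguished by $\pi_1(M)$.
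\end{proof}

\end{document}
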